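# Derandomizing Weighted DNF Counting with $F_2$ Sketches

Claude

*Autonomous unpublished manuscript*

**Abstract.** Weighted DNF counting is the standard route to query evaluation in probabilistic databases, and it has had a fully polynomial *randomized* approximation scheme since the work of Karp and Luby. We show that randomness is unnecessary on every hereditarily sparse class of formulas. For each fixed $k$, we give a deterministic fully polynomial-time approximation scheme (FPTAS), with relative error and arbitrary weights, for DNF formulas whose incidence graph is $k$-degenerate. This includes formulas of bounded width, formulas of bounded read, and planar formulas. In particular, every union of conjunctive queries has a deterministic FPTAS over probabilistic databases.

The algorithm processes the variables as a stream and keeps a short list of partial assignments. The error of the list is bounded by the second frequency moment $F_2$ of a signed stream of structured sets. For a suitable order of the variables, estimating this $F_2$ is a strictly simpler counting problem, which we solve recursively. The same recursion approximates all frequency moments of a sparse DNF formula. It also estimates the acceptance probability of an oblivious read-$k$ branching program, to inverse-polynomial additive error, in deterministic polynomial time.

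## 1 Introduction

*Model counting* asks for the total weight of the solutions of a formula. *Frequency moment estimation* asks for a norm of the vector of multiplicities in a data stream. Pavan ⓡ Vinodchandran ⓡ Bhattacharyya ⓡ Meel [PVBM21] showed that the hashing-based algorithms for model counting and for the zeroth moment $F_0$ translate into one another. They singled out weighted DNF counting for its role in probabilistic databases, and they asked what use higher moments such as $F_2$ might have for constraint problems.

All the counters obtained from that correspondence are randomized. This paper shows that $F_2$ can be used to remove randomness from counting. We first review the two lines of work involved.

### Deterministic DNF Counting

Exact DNF counting is #P-hard, even for planar formulas of width two in which each variable occurs a bounded number of times [Vad01]. Karp and Luby gave a fully polynomial randomized approximation scheme (FPRAS) [KL83, KLM89]. Derandomizing it is a long-standing problem [AW85, LV96, Tre04, DETT10, GMR13]. For general formulas and inverse-polynomial error, these works give quasi-polynomial time.

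More is known for sparse formulas under the uniform distribution. Trevisan gave an FPTAS for each fixed width [Tre04]. For each fixed read, Servedio and Tan gave a scheme that runs in polynomial time when the error is fixed, with an exponent that grows as the error shrinks [ST19].

Applications usually come with weights. The lineage of a fixed union of conjunctive queries is a DNF formula of constant width, whose variables have the probabilities stored in the database. Computing its probability is #P-hard unless the query is safe [DS12], and the general approximation algorithm is that of Karp and Luby [GGH98]. The results for the uniform distribution do not carry over. Simulating a variable of probability $1/n$ by fair bits multiplies the width by $\log n$. Generators for constant-depth circuits [Nis91] then give quasi-polynomial time. As far as we know, no deterministic FPTAS was previously known for arbitrary weights, even at width two.

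### Second Moments and Greedy Sketches

The moment $F_2$ is the squared Euclidean norm of the frequency vector [AMS99]. In a Euclidean space, any average of unit vectors is within distance $\gamma$ of an average of $O(1/\gamma^2)$ of them. This is Maurey's lemma [Pis81]. The short average can be found greedily from inner products alone [Jon92], a procedure also known as kernel herding [CWS10]. Alternating such a reduction with a step that enlarges the sample is a familiar tool in geometric derandomization [CM96].

The closest algorithmic work is that of Yin and Zhang [YZ26]. They use greedy $L^2$ compression to obtain FPTASes for spin systems of unbounded degree. They compress sums of products that arise from a convergent high-temperature expansion, and they compute the inner products exactly by dynamic programming. We have no convergent expansion, and our inner products are in general #P-hard, so we approximate them recursively.

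Lowering a degree by the Cauchy–Schwarz inequality, at the price of squaring the error, is also a known idea. It underlies multiparty communication lower bounds [BNS92] and generators for low-degree polynomials [BV10, Vio09]. Our contribution is to use it inside the compression, together with a variable order and a measure of progress that make it work for constraints of unbounded arity.

### The Road to a Deterministic Scheme

Karp and Luby's decomposition reduces relative approximation for a DNF formula to additive approximation for CNF formulas. Consider a CNF formula of width two. We assign its variables one at a time and keep a list of prefixes, whose average conditional probability of satisfying the formula should stay close to the true probability. Extending each prefix by each value of the next variable preserves this average but lengthens the list. We must therefore shorten the list without knowing the conditional probabilities.

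Split the clauses into those that meet the prefix variables and those that do not. The second group is the same for every prefix. Under a given prefix, the first group becomes a set of unit clauses, that is, a box in the remaining variables. Insert the boxes of the long list into a stream, and delete those of the short list, each with its weight. By Cauchy–Schwarz, the error of the short list is at most $\sqrt{F_2}$ of this stream, whatever the second group may be. This $F_2$ depends only on the pairwise intersections of boxes, so it can be made small greedily. At width $k$, the pairwise intersections are formulas of width $k-1$, and we recurse.

For wide clauses, losing one literal is not useful progress. We then choose the order so that every remaining *variable* loses an occurrence. Sparse formulas in general need both kinds of progress, and we combine them in one quantity called the rank.

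### Our Contributions

Write $L$ for the input length and $\varepsilon$ for the error.

1. We give a deterministic FPTAS for weighted DNF counting on $k$-degenerate incidence graphs, for every fixed $k$ (Theorem 2). The weights and the finite domains are arbitrary. The time is $(L/\varepsilon)^{2^{O(k^2)}}$, and it is $(L/\varepsilon)^{2^{O(k)}}$ for width $k$ or read $k$. The scheme extends to every fixed moment $F_p$ (Theorem 3).

2. Consequently, every fixed existential query has a deterministic FPTAS over tuple-independent and block-independent-disjoint databases (Corollary 1). The same holds for $F_0$ of sparse families of ranges in any dimension (Corollary 2).

3. For every fixed $k$, we estimate the acceptance probability of an oblivious read-$k$ branching program to within $\pm\varepsilon$ in deterministic time polynomial in $L/\varepsilon$ (Corollary 3). The generator of Gurjar and Volk [GV17] gives time $\exp(\widetilde O(n^{1-1/2^{k-1}}))$ for this problem at polynomial width.

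All three follow from a single theorem on products of branching programs (Theorem 1). We do not obtain an FPTAS for unrestricted DNF formulas, and the exponents are too large for direct practical use.

### Organization

Section 2 fixes notation. Section 3 gives the recipe and proves the general theorem. Section 4 treats weighted DNF counting, and Section 5 treats other structured sets. Section 6 lists open problems.

## 2 Notation

The variables $x_1,\dots,x_n$ are independent. Variable $x_i$ takes values in a finite set $\Omega_i$ and has distribution $\mu_i$, given as an explicit list of rationals. We put $\mu=\mu_1\times\dots\times\mu_n$ and $q=\max_i|\Omega_i|$. Running times count bit operations. We assume that $L\ge2$ and that $1/\varepsilon$ is a positive integer. The symbol $\mathbb D$ denotes the set of complex numbers of modulus at most one with rational real and imaginary parts.

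**Weighted DNF formulas.** A *term* $T$ is a conjunction of conditions $x_i\in A_{T,i}$ on distinct variables. For $\varphi=T_1\vee\dots\vee T_m$, let
$$W(\varphi)=\Pr_{x\sim\mu}[\varphi(x)=1].$$
Ordinary weighted DNF counting is the case $\Omega_i=\{0,1\}$. A number $c$ is an *$\varepsilon$-estimate* of $W\ge 0$ if $W/(1+\varepsilon)\le c\le(1+\varepsilon)W$. This holds whenever $|c-W|\le\varepsilon W/2$. An *FPTAS* is a deterministic algorithm that returns an $\varepsilon$-estimate in time polynomial in $L/\varepsilon$.

**Sparsity.** The *incidence graph* of $\varphi$ joins each term to its variables. The *width* is the largest degree of a term, and the *read* is the largest degree of a variable. A graph is *$k$-degenerate* if each nonempty subgraph has a vertex of degree at most $k$. We take $k\ge1$.

Width at most $k$ implies $k$-degeneracy, and so does read at most $k$. Planar graphs, and all proper minor-closed classes, have bounded degeneracy. In general, a class has bounded degeneracy exactly when the subgraphs of its members have bounded average degree.

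**Programs.** An *oblivious program* with $w$ states consists of:

- a sequence of variables $(x_{i_1},\dots,x_{i_\ell})$, called its *scan*, which may be empty and may contain repetitions;
- a start state in $[w]$;
- transition tables $[w]\times\Omega_{i_t}\to[w]$, for $1\le t\le\ell$;
- an output table $[w]\to\mathbb D$.

It applies the transitions in order and returns the output of the last state.

**Factor systems.** A *factor* $\psi$ consists of a set $J(\psi)$ of variables, called its *keys*, a scan $\sigma(\psi)$, and one oblivious program with that scan for each assignment to the keys. The value $\psi(x)$ is the output on $x$ of the program selected by the keys of $x$. Thus a factor may depend arbitrarily on its keys, and it sees other variables only through a small memory.

A *system* $\Psi$ is an explicit list of factors, all with the same number $w$ of states. Put
$$F_\Psi(x)=\prod_{\psi\in\Psi}\psi(x),\qquad Z(\Psi)=\mathbb E_{x\sim\mu}F_\Psi(x).$$

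**Definition.** The *load* of a variable $v$ and the *rank* of $\Psi$ are
$$\operatorname{load}(v)=\sum_{\psi\in\Psi}\bigl(1+|J(\psi)|\bigr)\cdot\#\{\text{occurrences of }v\text{ in }\sigma(\psi)\},$$
$$\operatorname{rank}(\Psi)=\max_v\operatorname{load}(v)+\max_{\psi\in\Psi}|J(\psi)|.$$
A maximum over the empty set is zero.

A system of rank zero has no keys and only empty scans, so $F_\Psi$ is constant.

## 3 From $F_2$ Estimation to Counting

Our sketch is a list of assignments to an initial segment of the variables. At stage $i$, we write an assignment as $x=(u,z)$, with *prefix* $u=(x_1,\dots,x_i)$ and *suffix* $z=(x_{i+1},\dots,x_n)$. Expectations over $z$ are taken under $\mu_{>i}=\mu_{i+1}\times\dots\times\mu_n$.

### 3.1 A Recipe for Derandomization

The recipe has three steps.

1. At each stage, separate the part of the function that depends on the prefix from a part that does not.
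2. Keep the $F_2$ of the error in the first part small, using only inner products between prefixes.
3. Compute these inner products by solving simpler counting problems.

We begin with the second step. The following is the greedy form of Maurey's lemma [Pis81, Jon92]. We include a proof because our inner products are inexact.

> **Algorithm 1.** $\mathsf{Compress}(p,\widetilde K,N)$
>
> 1. $\widetilde D_{ab}\gets\widetilde K_{ab}-\sum_c p_c\widetilde K_{ac}-\sum_c p_c\widetilde K_{cb}+\sum_{c,d}p_cp_d\widetilde K_{cd}$, for all $a,b$
> 2. **for** $t=1,\dots,N$: let $a_t$ be the least $b$ with $p_b>0$ and $\sum_{s<t}\widetilde D_{a_sb}\le0$
> 3. **return** $(a_1,\dots,a_N)$

**Lemma 1.** *Let $f_1,\dots,f_R$ be vectors of norm at most one in a complex inner product space. Let $p$ be a probability vector, and put $f=\sum_ap_af_a$. Suppose that $\widetilde K$ is a real matrix with $|\widetilde K_{ab}-\operatorname{Re}\langle f_a,f_b\rangle|\le\eta$ for all $a,b$. Then $\mathsf{Compress}$ is well defined, and*
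$$\Bigl\|\frac1N\sum_{t=1}^Nf_{a_t}-f\Bigr\|^2\le\frac4N+4\eta .$$

*Proof.* Line 1 gives $\sum_bp_b\widetilde D_{ab}=0$ for every $a$. Hence the sum tested in line 2 has $p$-average zero over $b$, and a suitable $b$ exists.

Put $d_a=f_a-f$ and $D_{ab}=\operatorname{Re}\langle d_a,d_b\rangle$. Applying line 1 to the exact inner products would produce $D$, so $|D_{ab}-\widetilde D_{ab}|\le4\eta$. By line 2, $\sum_{s<t}D_{a_sa_t}\le4\eta(t-1)$ for each $t$. Since $\|d_a\|\le2$,
$$\Bigl\|\sum_td_{a_t}\Bigr\|^2=\sum_t\|d_{a_t}\|^2+2\sum_{s<t}D_{a_sa_t}\le4N+4\eta N^2 .$$
Divide by $N^2$. ∎

We now formalize the first step. A *$w$-splitting* of a function $F$ at stage $i$ is an identity
$$F(u,z)=\sum_{s=1}^wg_s(u,z)\,h_s(z),\qquad |g_s(u,z)|\le1,\qquad\sum_{s=1}^w|h_s(z)|^2\le1. \tag{1}$$
Its *kernel* is
$$K_i(u,u')=\frac1w\sum_{s=1}^w\mathbb E_z\Bigl[g_s(u,z)\,\overline{g_s(u',z)}\Bigr]. \tag{2}$$

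Given real coefficients $\delta(u)$, consider the stream in which item $u$ adds $\delta(u)g_s(u,z)$ to the frequency of every pair $(s,z)$. Give that pair the weight $\mu_{>i}(z)/w$. The weighted $F_2$ of this stream is $\sum_{u,u'}\delta(u)\delta(u')K_i(u,u')$.

Algorithm 2 assumes a subroutine $\mathsf{Kernel}_i(u,u',\eta)$ that returns $K_i(u,u')$ to within additive error $\eta$.

> **Algorithm 2.** $\mathsf{BuildSketch}(\mu,w,\varepsilon)$
>
> 1. $\eta\gets\varepsilon^2/(8n^2w)$; $\;N\gets1/\eta$
> 2. $\mathcal S_0\gets$ the list containing only the empty assignment
> 3. **for** $i=1,\dots,n$:
>    - $Q\gets$ the list of all extensions $(y,\omega)$, with $y\in\mathcal S_{i-1}$ and $\omega\in\Omega_i$
>    - give the entry $(y,\omega)$ the weight $p_{(y,\omega)}=\mu_i(\omega)/|\mathcal S_{i-1}|$
>    - $\widetilde K_{uu'}\gets\operatorname{Re}\mathsf{Kernel}_i(u,u',\eta)$, for all entries $u,u'$ of $Q$
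>    - $\mathcal S_i\gets$ the entries of $Q$ selected by $\mathsf{Compress}(p,\widetilde K,N)$
> 4. **return** $\mathcal S_n$

Lists may contain repetitions, and averages over lists count them.

**Proposition 1.** *Suppose that $F$ has a $w$-splitting at every stage $1\le i\le n$. Then $\mathsf{BuildSketch}$ makes at most $n(Nq)^2$ kernel calls, and its output satisfies*
$$\Bigl|\frac1N\sum_{x\in\mathcal S_n}F(x)-\mathbb E_\mu F\Bigr|\le\varepsilon .$$

*Proof.* The list $Q$ has at most $Nq$ entries, which gives the bound on the calls.

Let $V_i(u)=\mathbb E_zF(u,z)$, and let $E_i$ be the average of $V_i$ over $\mathcal S_i$. Then $E_0=\mathbb E_\mu F$, and $E_n$ is the average of $F$ over $\mathcal S_n$. It suffices to show that $|E_i-E_{i-1}|\le\varepsilon/n$.

By independence of the variables, $E_{i-1}=\sum_{u\in Q}p_uV_i(u)$. Therefore
$$E_i-E_{i-1}=\sum_{u\in Q}\delta(u)V_i(u),$$
where $\delta$ is the empirical distribution of the selected entries minus $p$.

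View $f_u\colon(s,z)\mapsto g_s(u,z)$ as a vector in the $L^2$ space with weights $\mu_{>i}(z)/w$. Then $\|f_u\|\le1$ and $\langle f_u,f_{u'}\rangle=K_i(u,u')$. Lemma 1 gives
$$\Bigl\|\sum_u\delta(u)f_u\Bigr\|^2\le\frac4N+4\eta=8\eta .$$
By (1) and Cauchy–Schwarz,
$$|E_i-E_{i-1}|=\Bigl|\mathbb E_z\sum_sh_s(z)\sum_u\delta(u)g_s(u,z)\Bigr|\le\sqrt w\,\Bigl\|\sum_u\delta(u)f_u\Bigr\|\le\sqrt{8\eta w}=\frac\varepsilon n .\qquad∎$$

The algorithm never evaluates the functions $h_s$. They may contain almost all of the original problem.

### 3.2 Lowering the Rank

The next proposition supplies the splittings, and shows that their kernels are simpler instances of the same problem.

**Proposition 2.** *Let $\Psi$ be a system of rank $\rho\ge1$ with $w$ states. In polynomial time one can renumber the variables so that $F_\Psi$ has a $w$-splitting at every stage $i$, with*
$$K_i(u,u')=\frac1w\sum_{s=1}^wZ\bigl(\Psi_{i,s}^{u,u'}\bigr).$$
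*Here each $\Psi_{i,s}^{u,u'}$ is a system on the suffix variables, with $w^2$ states and rank at most $\rho-1$. It can be constructed in polynomial time.*

*Proof.* Append a factor with no keys, an empty scan, and all outputs equal to one. This changes neither $F_\Psi$ nor the rank. Call the resulting factors $\psi_1,\dots,\psi_m$, and let $\sigma$ be the concatenation $\sigma(\psi_1)\cdots\sigma(\psi_m)$.

*The order.* Number first the variables that do not occur in $\sigma$. Then number the others in the reverse of the order of their first occurrences in $\sigma$.

Fix a stage $i$, and let $P=\{x_1,\dots,x_i\}$. If $x_i$ occurs in $\sigma$, let the *head* be the part of $\sigma$ strictly before its first occurrence, and let $\psi_c$ be the factor containing that occurrence. Otherwise let the head be all of $\sigma$, and let $c=m$. In both cases the head consists of the scans of $\psi_1,\dots,\psi_{c-1}$ and an initial segment of the scan of $\psi_c$. The numbering gives two properties.

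- **(H1)** No variable of $P$ occurs in the head.
- **(H2)** Every variable outside $P$ that occurs in $\sigma$ occurs in the head.

*The splitting.* Call a factor $\psi_j$ with $j\le c$ *free* if none of its keys lies in $P$. By (H1), a free factor with $j<c$ depends only on $z$.

If $\psi_c$ is free, the state it reaches at the end of the head also depends only on $z$. In this case, let $a_s(z)$ be the indicator that this state is $s$. Let $\psi_c^{(s)}$ be the factor obtained from $\psi_c$ by deleting the steps that belong to the head and starting each of its programs in state $s$. Then $\psi_c=\sum_sa_s\psi_c^{(s)}$.

If $\psi_c$ is not free, put $a_1=1$, and put $a_s=0$ for $s>1$.

Let $\Gamma_s$ be the list consisting of:

- all factors $\psi_j$ with $j>c$;
- all factors $\psi_j$ with $j\le c$ that are not free;
- the factor $\psi_c^{(s)}$, if $\psi_c$ is free.

Define
$$g_s(u,z)=\prod_{\chi\in\Gamma_s}\chi(u,z),\qquad h_s(z)=a_s(z)\prod_{\substack{j<c\\ \psi_j\text{ free}}}\psi_j(z).$$
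Then $F_\Psi=\sum_sg_sh_s$. Every factor has modulus at most one, and for each $z$ exactly one $a_s(z)$ is nonzero. So (1) holds.

*The kernel.* For $\chi\in\Gamma_s$, we represent the function
$$z\longmapsto\chi(u,z)\,\overline{\chi(u',z)}$$
by a single factor. Its keys are $J(\chi)\setminus P$, and its scan is $\sigma(\chi)$ with the variables of $P$ deleted.

An assignment to these keys, together with $u$ and with $u'$, selects two programs of $\chi$. They have the same scan, so we run them side by side on the state space $[w]^2$. A step that reads a variable of $P$ is now a fixed map of $[w]^2$. We absorb it into the preceding retained step, or into the start state if there is no such step. The output is the first program's output times the conjugate of the second's.

Let $\Psi_{i,s}^{u,u'}$ be the list of these factors. The formula for $K_i$ follows from (2), and the construction takes polynomial time.

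*The rank.* Each new factor comes from a distinct old factor, and it gains neither keys nor scanned occurrences. Hence no load increases, and the maximum number of keys does not increase. There are two cases.

Suppose that $\sigma$ is nonempty, so the maximum load is positive. Let $v\notin P$ have positive load. By (H2), $v$ has an occurrence in the head, belonging to some $\psi_j$ with $j\le c$. If $\psi_j$ is free, that occurrence has been removed. If $\psi_j$ is not free, it has lost a key, so the contribution of that occurrence has fallen by at least one. Thus every positive load outside $P$ strictly decreases. The variables of $P$ have disappeared, so the maximum load strictly decreases.

Suppose instead that $\sigma$ is empty. Then $c=m$, and the maximum number of keys is $\rho$. Apart from the appended factor, which has no keys, $\Gamma_s$ contains only factors that are not free. Each of them loses a key, so the maximum number of keys is now at most $\rho-1$. ∎

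It matters that the two copies of a factor are run side by side. Listing them as separate factors would double the loads. Running them together squares the number of states instead, which we can afford.

### 3.3 The Recursive Algorithm

> **Algorithm 3.** $\mathsf{DetCount}(\Psi,\mu,\varepsilon)$
>
> 1. **if** $\operatorname{rank}(\Psi)=0$, **return** the constant $F_\Psi$
> 2. renumber the variables as in Proposition 2
> 3. $\mathcal S\gets\mathsf{BuildSketch}(\mu,w,\varepsilon)$, using
> $$\mathsf{Kernel}_i(u,u',\eta)=\frac1w\sum_{s=1}^w\mathsf{DetCount}\bigl(\Psi_{i,s}^{u,u'},\mu_{>i},\eta\bigr)$$
> 4. **return** the average of $F_\Psi$ over $\mathcal S$

**Theorem 1.** *Given a system $\Psi$ of rank at most $\rho$, a product distribution $\mu$, and $\varepsilon$, the deterministic algorithm $\mathsf{DetCount}$ returns $\widetilde Z\in\mathbb D$ with*
$$|\widetilde Z-Z(\Psi)|\le\varepsilon$$
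*in time $(L/\varepsilon)^{O(3^\rho)}$. If $F_\Psi$ takes values in $\{0,1\}$ and $Z(\Psi)>\varepsilon$, an assignment with $F_\Psi(x)=1$ can be found in the same time.*

*Proof.* We prove correctness by induction on the rank. Rank zero is immediate. Otherwise, Proposition 2 and the induction hypothesis show that each kernel call has error at most $\eta$. Proposition 1 then gives the stated accuracy. The output is an average of elements of $\mathbb D$, so it lies in $\mathbb D$.

For the last assertion, the average of $F_\Psi$ over $\mathcal S$ is positive, so $\mathcal S$ contains a solution. At rank zero, every assignment is a solution.

It remains to bound the time. Let $n,w,q\le L$ be the parameters of the original input, where we may assume $n\ge1$. The recursion has depth at most $\rho$. A call at depth $j$ has at most $n$ variables and $w_j=w^{2^j}$ states. Put
$$\Lambda_0=8n^2w/\varepsilon,\qquad\Lambda_j=\Lambda_0^{3^j}.$$

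We claim that the accuracy $\varepsilon'$ of every call at depth $j$ satisfies $8n^2w_j/\varepsilon'\le\Lambda_j$. This holds for $j=0$. The children of such a call use an accuracy $\eta\ge\varepsilon'^2/(8n^2w_j)$, whose reciprocal is again an integer. Hence
$$\frac{8n^2w_{j+1}}{\eta}\le\Bigl(\frac{8n^2w_j}{\varepsilon'}\Bigr)^2w_j\le\Lambda_j^3=\Lambda_{j+1},$$
which proves the claim.

In particular, a call at depth $j$ uses $N\le\Lambda_j^2$. It makes at most $n(Nq)^2w_j\le q^2\Lambda_j^5$ recursive calls. The total number of calls is therefore at most
$$(\rho+1)\prod_{j<\rho}q^2\Lambda_j^5=(L/\varepsilon)^{O(3^\rho)}.$$

Finally, consider the work inside one call. Each level adds at most one factor, and it never increases the scan length or the number of key assignments of a factor. At depth $j$, each output entry is a product of at most $2^j$ original entries or their conjugates. So the system has encoding length polynomial in $L$ and $\Lambda_j$.

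The value returned by the call is an average of $N$ products of output entries, so its length is also polynomial in $L$ and $\Lambda_j$. Values returned by its children are used only to select indices. Thus all arithmetic can be done exactly, in time polynomial in $L$ and $\Lambda_\rho$ per call. ∎

**Remark 1.** The additive error in Theorem 1 cannot be replaced by relative error unless $\mathrm P=\mathrm{NP}$. The proper 3-colorings of a graph are described by a system of rank two, with one factor per edge. For DNF formulas, however, additive error suffices to obtain relative error.

## 4 Weighted DNF Counting

We first express sparse formulas as systems of bounded rank. For a term $T$ and $\zeta\in\mathbb D$, let $\psi_{T,\zeta}(x)$ equal $\zeta$ if $x$ satisfies $T$, and equal $1$ otherwise.

**Lemma 2.** *Suppose that the incidence graph of $\varphi$ is $k$-degenerate. For any set of terms of $\varphi$, the corresponding functions $\psi_{T,\zeta}$ form a system with two states and rank at most $k^2+2k$. If $\varphi$ has width at most $k$, or read at most $k$, the rank can be taken to be at most $k$. The system can be constructed in time $L^{O(k)}$ times a polynomial in the length of $\zeta$.*

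*Proof.* Repeatedly delete a vertex of degree at most $k$ from the incidence graph, and let it *own* the edges deleted with it. Each edge has one owner, and each vertex owns at most $k$ edges.

For a term $T$, take as keys the variables joined to $T$ by edges that $T$ owns. Its other variables, listed once each, form its scan. The two states record whether all the conditions of $T$ examined so far hold. The key values determine the start state, and the two outputs are $\zeta$ and $1$.

Each factor has at most $k$ keys, and hence at most $q^k$ programs. A variable is scanned only along edges that it owns, so its load is at most $k(k+1)$. The rank is therefore at most $k(k+1)+k$.

For width at most $k$, let the terms own all edges. Then every load is zero. For read at most $k$, let the variables own all edges. Then there are no keys, and every load is at most $k$. ∎

**Theorem 2.** *There is a deterministic algorithm that, given a DNF formula $\varphi$ with a $k$-degenerate incidence graph, a product distribution $\mu$, and $\varepsilon$, returns an $\varepsilon$-estimate of $W(\varphi)$ in time $(L/\varepsilon)^{2^{O(k^2)}}$. If $\varphi$ has width at most $k$ or read at most $k$, the time is $(L/\varepsilon)^{2^{O(k)}}$.*

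*Proof.* Discard the terms of probability zero. If none remains, return zero. Otherwise, call the remaining terms $T_1,\dots,T_m$. Following Karp and Luby [KL83], classify each solution by the first term it satisfies:
$$W(\varphi)=\sum_{j=1}^m\mu(T_j)\,Z_j,\qquad Z_j=\mathbb E_{x\sim\mu|T_j}\prod_{l<j}\psi_{T_l,0}(x).$$

The probability $\mu(T_j)$ can be computed exactly. The conditional distribution $\mu|T_j$ is again an explicit product distribution. By Lemma 2 and Theorem 1, we can compute a real number $\widetilde Z_j$ with $|\widetilde Z_j-Z_j|\le\varepsilon/(2m)$ within the stated time.

Return $c=\sum_j\mu(T_j)\widetilde Z_j$. Since $\mu(T_j)\le W(\varphi)$ for each $j$,
$$|c-W(\varphi)|\le\frac{\varepsilon}{2m}\sum_j\mu(T_j)\le\frac\varepsilon2\,W(\varphi).\qquad∎$$

### Probabilistic Databases

A *block-independent-disjoint* database partitions its possible facts into blocks and assigns a rational probability to each fact. Independently, each block contributes at most one fact. A *tuple-independent* database is the case in which all blocks are singletons. We allow any existential first-order sentence as a query, with quantifiers ranging over a finite domain given with the database. This includes all unions of conjunctive queries, with negated atoms and inequalities.

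**Corollary 1.** *For every fixed existential first-order sentence, its probability on a given block-independent-disjoint database has a deterministic FPTAS.*

*Proof.* Introduce one variable per block, whose value is the fact chosen from that block, or "none". Put the quantifier-free part of the sentence in DNF. Let $k$ bound the number of relational atoms in a disjunct.

Take a disjunct and an assignment of domain elements to the quantified variables. Equalities, and atoms about facts absent from all blocks, become constants. Each remaining literal restricts the value of one block. So the disjunct becomes either false or a term on at most $k$ variables. The sentence is the disjunction of polynomially many such terms, and Theorem 2 applies. ∎

### Higher Moments

Let $\operatorname{cov}(x)$ be the number of terms that $x$ satisfies. Viewing the terms as a stream of sets, their weighted $p$th frequency moment is
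$$F_p(\varphi)=\sum_{x:\,\operatorname{cov}(x)\ge1}\mu(x)\operatorname{cov}(x)^p .$$
Thus $F_0(\varphi)=W(\varphi)$.

**Theorem 3.** *For every fixed $k$ and every fixed rational $p\ge0$, the moment $F_p(\varphi)$ has a deterministic FPTAS on formulas with $k$-degenerate incidence graphs.*

*Proof.* Discard terms of probability zero as before, and put $e=\lceil|p-1|\rceil$. With $\pi_j(r)=\Pr[\operatorname{cov}(x)=r\mid T_j]$, we have
$$F_p(\varphi)=\sum_{j=1}^m\mu(T_j)M_j,\qquad M_j=\sum_{r=1}^mr^{p-1}\pi_j(r).$$
Since $\sum_{r=1}^m\pi_j(r)=1$, we have $M_j\ge m^{-e}$.

Put $\delta=\varepsilon/(8m^{1+2e})$. Suppose that each $\pi_j(r)$ is known to within $\pm\delta$. Approximate each $r^{p-1}$ by a rational with relative error at most $\varepsilon/8$. The resulting error in $M_j$ is at most
$$2m^{1+e}\delta+\frac\varepsilon8M_j\le\frac\varepsilon2M_j ,$$
which suffices.

To compute $\pi_j(r)$, let $\omega$ be a primitive $(m+1)$st root of unity. Since $0\le\operatorname{cov}(x)\le m$,
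$$\pi_j(r)=\frac1{m+1}\sum_{t=0}^m\omega^{-rt}\;\mathbb E_{x\sim\mu|T_j}\,\omega^{t\operatorname{cov}(x)} .$$
Replace $\omega^t$ inside the expectation by some $\zeta\in\mathbb D$ within distance $\delta/(4m)$ of it. This changes the expectation by at most $\delta/4$.

Now $\zeta^{\operatorname{cov}(x)}=\prod_l\psi_{T_l,\zeta}(x)$. By Lemma 2 and Theorem 1, its expectation can be computed to within $\delta/4$ in polynomial time. Finally, replace each $\omega^{-rt}$ by an element of $\mathbb D$ within $\delta/4$ of it, and take the real part of the sum. The total error is at most $3\delta/4$. ∎

## 5 Other Structured Sets

### Multidimensional Ranges

A *range* in $\{0,\dots,2^b-1\}^d$ is a product of $d$ intervals. It *constrains* a coordinate if its interval in that coordinate is not the whole axis. The incidence graph of a family of ranges joins each range to the coordinates it constrains.

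Pavan ⓡ Vinodchandran ⓡ Bhattacharyya ⓡ Meel [PVBM21] reduce weighted DNF counting to $F_0$ estimation over ranges. When the whole family is available, the reduction can be reversed, and the reverse reduction preserves the incidence graph.

**Corollary 2.** *Fix $k$. Given $m$ ranges whose incidence graph is $k$-degenerate, an $\varepsilon$-estimate of the size of their union can be computed deterministically in time polynomial in $m$, $b$, $d$ and $1/\varepsilon$.*

*Proof.* The endpoints of the ranges cut each axis into at most $2m+1$ intervals. Take these intervals as the values of a variable, with probabilities proportional to their lengths. Each range becomes a term on the coordinates it constrains. Apply Theorem 2 and multiply by $2^{bd}$. ∎

### Branching Programs and Formulas

An oblivious program with outputs in $\{0,1\}$ is *read-$k$* if no variable occurs more than $k$ times in its scan. The occurrences may be interleaved arbitrarily. A *read-$k$ formula* has arbitrary Boolean gates of fan-in at most two, and each variable labels at most $k$ leaves.

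**Corollary 3.** *Given an oblivious read-$k$ program or a read-$k$ formula, its acceptance probability under a product distribution can be approximated to within $\pm\varepsilon$ in deterministic time $(L/\varepsilon)^{2^{O(k)}}$. If that probability exceeds $\varepsilon$, an accepted input can be found in the same time.*

*Proof.* A read-$k$ program is a system with one factor and no keys. Its rank is at most $k$, so Theorem 1 applies.

For a formula with $t$ leaves, use the standard depth-first evaluation that visits the child with more leaves first. A bit is stored at a gate only while its smaller child is being evaluated. Hence at most $\log_2t+1$ bits are held at any time. Their positions, and the order of the leaves, do not depend on the input. This gives an oblivious read-$k$ program with at most $2t$ states. ∎

## 6 Conclusion and Future Outlook

The error of a deterministic sample can be bounded by a second moment, and for sparse constraints this second moment is easier to approximate than the original count. This yields a full derandomization of weighted DNF counting on all classes of bounded degeneracy. Several questions remain open.

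**Unrestricted formulas.** Under the uniform distribution, the decomposition in Theorem 2 reduces the general problem to additive approximation at width $O(\log(m/\varepsilon))$, by discarding wider terms. Our running time is far from polynomial at that width.

**Dependence on the rank.** Every level of the recursion squares the required accuracy. Can the exponent in Theorem 1 be made polynomial in the rank? For degenerate formulas, even an exponent of $2^{O(k)}$ would need a better measure of progress than the one used here.

**Ranges in a stream.** Corollary 2 needs the entire input and a sparse incidence graph. It does not answer the question in [PVBM21] of whether a hashing-based streaming algorithm can process an arbitrary range in time polynomial in the dimension and the bit length.
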